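\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,amsfonts}
\usepackage[english]{babel}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\def\A{\mbox{\boldmath $A$}}
\def\J{\mbox{\boldmath $J$}}
\newcommand{\Q}{\mathcal{Q}}

\title{On the existence of digraphs of fixed diameter\\ larger than the Kautz digraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
A digraph of maximum out-degree $d$ and diameter $k$ has at most $M_{d,k}=1+d+\cdots+d^k$ vertices. For $d\geq 3$ the largest examples in the literature are the Kautz digraphs of 1968, whose order $d^k+d^{k-1}$ accounts for the two leading terms of this Moore bound.

In this paper we show that any number of leading terms is attained already for a fixed diameter. For every $h\geq 2$ and every $k\geq 19h+8$ we construct digraphs of maximum out-degree at most $d$, diameter at most $k$ and order
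$$d^k+d^{k-1}+\cdots+d^{k-h}+O(d^{k-h-1}),$$
where the implied constant depends only on $h$. Hence the Kautz digraphs are not optimal for any $k\geq 46$ once $d$ exceeds an absolute constant. It also follows that, for every fixed diameter, the Moore bound is attained up to an error $O(M_{d,k}^{22/23})$.
\end{abstract}

\section{Introduction}

The directed degree/diameter problem asks for the largest order $n_{d,k}$ of a digraph with out-degrees at most $d$ and diameter at most $k$. Counting the walks that leave a vertex gives the Moore bound $n_{d,k}\leq M_{d,k}=1+d+\cdots+d^k$, and the inequality is strict for $d,k\geq 2$ by the work of Plesn\'{\i}k and Zn\'am \cite{PZ74} and of Bridges and Toueg \cite{BT80}. The main question since then has been the size of the defect $M_{d,k}-n_{d,k}$. We refer to Miller and \v{S}ir\'a\v{n} \cite{MS} for its history.

Work on upper bounds has concentrated on almost Moore digraphs, those of defect one, which exist for $k=2$ \cite{FYA}. Conde et al.\ \cite{CGGMM} reduced their nonexistence for $k\geq 3$ to a conjecture of Gimbert on cyclotomic polynomials. Messegu\'e, Miret and Sillasen \cite{MMS} excluded unconditionally those that have self-repeats and a diameter large in terms of the degree. Recently Kaur and Kumar \cite{KK} proved the conjecture, so that $n_{d,k}\leq M_{d,k}-2$ for all $d\geq 2$ and $k\geq 3$.

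The lower bounds are much older. The digraphs of Kautz \cite{Kautz} give $n_{d,k}\geq d^k+d^{k-1}$. For $d=2$ and $k\geq 4$ they are surpassed by Alegre's digraph and its iterated line digraphs, of order $25\cdot 2^{k-4}$, but for $d\geq 3$ we know of no larger published example (see \cite{FYA,MS}). Thus, for fixed $k\geq 3$ and large $d$, the defect was only known to lie between $2$ and $1+d+\cdots+d^{k-2}$. There was some evidence for the upper value. The Kautz digraphs are optimal for $k\leq 2$, and Bos\'ak \cite{Bosak} showed that the matrix equation behind them has no analogue with three or more consecutive powers. For undirected graphs of fixed diameter, even the leading term of the Moore bound was shown to be attained only recently, by Cames van Batenburg and Korsky \cite{CK}.

In this paper we prove that the defect is $O(d^{k-h-1})$ whenever $h\geq 2$ and $k\geq 19h+8$ (Theorem \ref{main}). So, as $d$ grows, the first $\lfloor (k+11)/19\rfloor$ terms of the Moore bound are correct, and the Kautz digraphs are not optimal for $k\geq 46$. We first reduce the problem to solving Bos\'ak's equation in many columns. We then introduce certain functions on the tree of words, called configurations, which provide exactly one route of length between $\ell-h$ and $\ell$ to every destination, where $\ell=10h+1$. We show that along a typical route the starting configuration is forgotten, so that routes with the same destination can be made to end at the same vertex. The exceptional vertices, which do remember their past, are reached through shortcuts.

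\section{Digraphs with many central vertices}

The distance from a vertex $u$ to a vertex $v$ is the least length of a directed walk from $u$ to $v$, and the diameter is the largest distance. We allow loops and parallel arcs. This has no effect on $n_{d,k}$, since removing loops and repeated arcs changes no distance.

Consider a digraph with all out-degrees equal to $d\geq 2$ whose adjacency matrix $\A$ satisfies
\begin{equation}\label{bosak}
\A^{\ell-h}+\cdots+\A^{\ell-1}+\A^{\ell}=\J,
\end{equation}
where $\J$ is the all-one matrix. It has diameter at most $\ell$ and order $d^{\ell-h}+\cdots+d^{\ell}$. The de Bruijn digraphs solve (\ref{bosak}) for $h=0$ and the Kautz digraphs solve it for $h=1$, while for $h\geq 2$ there is no solution \cite{Bosak} (see also \cite{Gimbert}).

We will only ask for (\ref{bosak}) to hold in many columns. Call a vertex {\em $\ell$-central} if it can be reached from every vertex in at most $\ell$ steps. The next lemma, a variant of the partial line digraph technique of Fiol and Llad\'o \cite{FL}, shows that the remaining vertices do no harm provided that they are not too far away.

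\begin{lemma}\label{central}
Let $\ell\leq k$ and let $G$ be a digraph with all out-degrees equal to $d$, diameter at most $k$ and at least $m$ vertices that are $\ell$-central. Then $n_{d,k}\geq m\,d^{k-\ell}$.
\end{lemma}

\begin{proof}
Call a walk of $G$ admissible if it has length $0$, or if it starts at an $\ell$-central vertex and has length at most $k-\ell$. Call it maximal if, in addition, it is not a proper final segment of an admissible walk. We define a digraph $H$ on the maximal walks. Given a maximal walk $W$ and an arc $f$ leaving its last vertex, take the longest admissible final segment of $Wf$, choose one maximal walk ending with this segment, and join $W$ to it. Then $H$ has out-degree $d$. It has at least $m\,d^{k-\ell}$ vertices, because all admissible walks of length $k-\ell$ are maximal.

Every walk $U$ of $G$ that starts at the last vertex of $W$ lifts, arc by arc, to a walk of $H$ that starts at $W$. Initial segments of admissible walks are admissible. Hence, by induction on the length of $U$, the last vertex of the lift ends with every admissible final segment of $U$. Now let $W'$ be any maximal walk. By the hypotheses we can choose $U$ of length at most $k$ ending with $W'$. The last vertex of its lift ends with $W'$, and so it equals $W'$ by maximality. Thus $H$ has diameter at most $k$.
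\end{proof}

\section{Configurations on the tree of words}

The aim of this section is to set up the rule by which routes will be chosen. From now on $h\geq 2$ is fixed, $d$ is large in terms of $h$, and implied constants depend only on $h$.

Let $\Sigma$ be an alphabet of $d$ letters. We single out $h+6$ {\em reserved} letters
$$0,\quad *,\quad \delta_1,\delta_2,\delta_3,\quad \tau_0,\tau_1,\ldots,\tau_h,$$
and call the others {\em ordinary}. We put $\tau=\tau_0\tau_1\cdots\tau_h$. The set $\Sigma^*$ of finite words is regarded as a tree rooted at the empty word $\varepsilon$, in which the {\em children} of $\xi$ are the words $i\xi$ with $i\in\Sigma$. We write $\xi_j$ for the $j$th letter of $\xi$ and $\xi^{(j)}=\xi_j\xi_{j+1}\cdots$ for the suffix that starts there. The suffixes of $\xi$ include $\varepsilon$ and $\xi$.

\begin{definition}
A configuration is a map $p:\Sigma^*\to\{0,1,\ldots,h\}$ with the following properties. If $p(\xi)=h$, then all children of $\xi$ have value $0$. If $p(\xi)<h$, then one child has value $p(\xi)+1$ and the others have value $0$. In this case that child is written $\kappa_p(\xi)\xi$, and the letter $\kappa_p(\xi)$ is called the record of $\xi$.

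A colouring of $p$ is a map $c:\Sigma^*\to\Sigma$ which gives the $d$ children of each word $d$ different colours, and satisfies $c(\kappa_p(\xi)\xi)=c(\xi)$ whenever $p(\xi)<h$.
\end{definition}

One should think of $\xi$ as the name of a destination, of $p(\xi)$ as the number of steps towards it that have already been made, and of $c(\xi)$ as the label of the next arc to follow. Passing $j$ times from a word to its parent, we see that
\begin{equation}\label{chain}
p(\xi)=j\leq|\xi|\quad\Longrightarrow\quad p(\xi^{(j+1)})=0\ \mbox{ and }\ c(\xi^{(j+1)})=c(\xi).
\end{equation}

Given $p$, a colouring $c$ and a letter $a$, we say that $\xi$ {\em advances} on $a$ if $p(\xi)<h$ and $c(\xi)=a$, and that it {\em restarts} on $a$ otherwise. The {\em step} with letter $a$ replaces $p$ by the map $p'$ defined by $p'(\xi)=p(\xi)+1$ if $\xi$ advances and $p'(\xi)=0$ if $\xi$ restarts.

\begin{lemma}\label{step}
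The map $p'$ is a configuration. A word that advances to a value less than $h$ keeps its record. A word $\xi$ that restarts records the letter $i$ with $c(i\xi)=a$.
\end{lemma}

\begin{proof}
All children of $\xi$ restart, except possibly the one coloured $a$. If $\xi$ advances, this child is $\kappa_p(\xi)\xi$. Its new value is $p'(\xi)+1$ if $p'(\xi)<h$ and $0$ if $p'(\xi)=h$. If $\xi$ restarts, then either $p(\xi)=h$ or $\kappa_p(\xi)\xi$ is not coloured $a$. In both cases the child coloured $a$ has value $0$, and so it advances to the value $1$.
\end{proof}

In particular, after a sequence of at least $h$ steps, every record was made during one of the last $h$ of them.

\subsection{The standard colouring}

Suppose that $c(\xi)$ is known. The {\em standard rule} colours the children of $\xi$ by $c(i\xi)=\pi(i)$, where $\pi$ is the identity if $p(\xi)=h$, and otherwise it is the product of transpositions
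$$\pi=\big(0\ \ c(\xi)\big)\circ\big(0\ \ \kappa_p(\xi)\big).$$
Here $(0\ 0)$ means the identity. Note that $\pi(\kappa_p(\xi))=c(\xi)$, as required. The following two properties are immediate.
\begin{itemize}
\item[(S1)] If $i\neq 0$ and $p(i\xi)=0$, then $c(i\xi)=i$, unless $p(\xi)<h$ and $c(\xi)=i$, in which case $c(i\xi)=0$.
\item[(S2)] If $\xi$ restarts on $a\neq 0$, then it records $a$, unless its previous record was $a$, in which case it records $0$.
\end{itemize}
The {\em standard colouring} of $p$ is obtained by setting $c(\varepsilon)=0$ and using the standard rule everywhere. A {\em standard step} is a step with this colouring.

Let $p^\circ$ be the configuration determined by $p^\circ(\varepsilon)=0$ and by the condition that every word of value $j<h$ has record $\tau_{h-j}$.

\begin{lemma}\label{base}
Starting from any configuration, the standard steps with $h$ ordinary letters followed by $\tau_0,\ldots,\tau_h$ lead to $p^\circ$.
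\end{lemma}

\begin{proof}
The $h$ letters that precede $\tau_j$ differ from $0$ and $\tau_j$. By (S2), no record equals $\tau_j$ just before the step with letter $\tau_j$, and so every word that restarts at this step records $\tau_j$. A word whose final value is $j<h$ restarted for the last time on $\tau_{h-j}$, and $\varepsilon$ restarts at every step.
\end{proof}

\subsection{Shortcuts}

With other colourings, any configuration $q$ can be reached from $p^\circ$ in $2h$ steps. Put $q_{2h}=p^\circ$. For $e=2h,\ldots,1$ we define a colouring $c_e$ of $q_e$, depending on $q$, and let $q_{e-1}$ be the result of the step with letter $*$. We refer to this as step $e$.

Set $c_e(\varepsilon)=*$ if $q(\varepsilon)\geq e$, and $c_e(\varepsilon)=0$ otherwise. Once $c_e(\xi)$ is known, colour the children of $\xi$ by the standard rule for $q_e$. If $\xi$ restarts on $*$, {\em select} a letter $s$ as follows:
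\begin{itemize}
\item if $q(\xi)=e-1<h$, then $s=\kappa_q(\xi)$;
\item otherwise, $s$ is the first of $\delta_1,\delta_2,\delta_3$ that is the record of $\xi$ neither in $q$ nor in $q_e$.
\end{itemize}
Then exchange the colours of $s\xi$ and of the child coloured $*$, so that $\xi$ records $s$ at step $e$.

\begin{lemma}\label{shortcut}
Each $c_e$ is a colouring of $q_e$, and $q_0=q$. Moreover, if $1\leq e\leq 2h$ and $\xi$ begins with an ordinary letter, then:
\begin{itemize}
\item[i)] if $q(\xi)\geq e$, then $q_e(\xi)=q(\xi)-e$ and $c_e(\xi)=*$;
\item[ii)] if $q(\xi)<e$, then $q_e(\xi)=0$ and $c_e(\xi)$ is the colour given by {\rm (S1)}.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that the steps before step $e$ are well defined and that $q(\xi)=e-1<h$. There are $2h-e\geq h$ such steps. Hence the record of $\xi$ in $q_e$, if it has one, was selected at one of them, and so it differs from $\kappa_q(\xi)$. That is,
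\begin{equation}\label{free}
q(\xi)=e-1<h\quad\Longrightarrow\quad q_e(\kappa_q(\xi)\xi)=0.
\end{equation}
Therefore the selected child $s\xi$ always has value $0$ in $q_e$. So does the child coloured $*$, because $\xi$ restarts on $*$. Exchanging their colours respects the definition of a colouring.

Next we show by induction on $|\xi|$ that
$$q_e(\xi)=q(\xi)-e\quad\mbox{for } 0\leq e\leq q(\xi).$$
For $\varepsilon$ this follows from the choice of $c_e(\varepsilon)$. Assume it for $\xi$. If $q(\xi)=h$, all children have value $0$ in both $q$ and $q_0$. If $q(\xi)=j<h$, then $\xi$ restarts at step $j+1$, records $\kappa_q(\xi)$, and advances at all later steps. Together with (\ref{free}) this gives the claim for $\kappa_q(\xi)\xi$, and the other children have value $0$ in both $q$ and $q_0$. This proves $q_0=q$ and (i).

For (ii), write $\xi=i\xi'$. The ordinary letter $i$ is not a record in $p^\circ$, and it can be selected for $\xi'$ only at step $q(\xi)$. Since $q(\xi)<e$, we get that $q_e(\xi)=0$ and that $\xi$ is not the selected child at step $e$. By (S1) the standard rule colours $\xi$ with $i$ or $0$, so the exchange does not affect it.
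\end{proof}

Let $c_0$ denote the standard colouring of $q_0=q$. We now collect the configurations that arise from standard steps and from leaving a shortcut before its end.

\begin{definition}
Let $0\leq e\leq 2h$ and $a\in\Sigma$, with $a\neq *$ if $e>0$. The operation $T_{e,a}$ sends $q$ to the result of the step from $q_e$ with colouring $c_e$ and letter $a$. We call $a$ the letter of the operation, and we call the operation standard if $e=0$. We denote by $\Q$ the set of configurations produced from $p^\circ$ by finite sequences of operations.
\end{definition}

\section{Forgetting the past}

In this section we show that the relevant part of a configuration of $\Q$ depends on few letters. The starting point is that along a branch of the tree at most one foreign letter can be on record.

\begin{lemma}\label{reset}
Let $u$ and $\rho$ be words and let $B=\{u'\rho : u' \mbox{ is a suffix of } u\}$. Let $\Lambda\subseteq\Sigma$ contain the reserved letters, the letters of $u$, and all colours $c_e(\rho)$ with $q\in\Q$, $0\leq e\leq 2h$ and $q_e(\rho)<h$. For $q\in\Q$ let $X(q)$ be the set of letters outside $\Lambda$ that are records in $q$ of words of $B$. Then:
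\begin{itemize}
\item[i)] $c_e(\xi)\in\Lambda\cup X(q)$ for all $\xi\in B$ with $q_e(\xi)<h$.
\item[ii)] If $a\notin\Lambda\cup X(q)$, then every word of $B$ has value $0$ and record $a$ in $T_{e,a}q$. Otherwise $X(T_{e,a}q)\subseteq X(q)$.
\item[iii)] $|X(q)|\leq 1$, and $X(T_{e,a}q)\subseteq\{a\}$ whenever $a\notin\Lambda$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\Lambda'=\Lambda\cup X(q)$. On $B$, the records in $q_e$ and the selected letters are reserved letters or records in $q$, so they lie in $\Lambda'$. Hence, if $\xi\in B$ has $q_e(\xi)=h$ or $c_e(\xi)\in\Lambda'$, the permutation $i\mapsto c_e(i\xi)$ is a product of transpositions of letters of $\Lambda'$. The first letter of the child of $\xi$ in $B$ lies in $\Lambda'$, and then so does its colour. Induction along $B$, starting at $\rho$, proves (i) and shows that for every $\xi\in B$ this permutation fixes all letters outside $\Lambda'$. Now (ii) follows from Lemma \ref{step}. Finally, (iii) follows from (ii) by induction on the number of operations, since $X(p^\circ)=\emptyset$.
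\end{proof}

When $\rho=\varepsilon$, the condition on the colours of $\rho$ holds automatically.

\subsection{Anchors}

The behaviour of a word depends in general on that of all its suffixes. The following words cut this dependence. Their role is similar to that of markers and synchronizing words in symbolic dynamics \cite{LM}.

\begin{definition}
An anchor is a word $\alpha=abv$ of length greater than $h$, where $a$ and $b$ are distinct ordinary letters that do not occur in $v$.
\end{definition}

The {\em code} of this anchor is a word $z$ of length $|\alpha|$, defined as follows. Put $z_1=a$ and $z_2=b$. Start from the configuration in which $\varepsilon$ has value $0$ and all records equal $b$, so that all suffixes of $v$ have value $0$. For $j=3,\ldots,|\alpha|$ in turn, let $z_j$ be the standard colour of $\alpha^{(j)}$ and make the standard step with letter $z_j$.

When $z_j$ is chosen, $\alpha^{(j)}$ has value $0$. Indeed, this holds for $j=3$, and if it holds for $j$ then $\alpha^{(j)}$ advances to the value $1$, which forces its parent $\alpha^{(j+1)}$ to have value $0$. So (S1) gives
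\begin{equation}\label{codeletters}
z_j\in\{\alpha_j,0\}\quad\mbox{whenever $\alpha_j$ is ordinary.}
\end{equation}
We say that a sequence of operations {\em ends with} $z_1\cdots z_j$ if its last $j$ operations have these letters and all of them, except possibly the first, are standard.

\begin{lemma}\label{code}
Let $\alpha$ be an anchor with code $z$, and let $2\leq j<|\alpha|$. If $q\in\Q$ is produced by a sequence of operations that ends with $z_1\cdots z_j$, then $c_0(\alpha^{(j+1)})=z_{j+1}$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{reset} with $\rho=\varepsilon$ and $u=v$, and with $\Lambda$ formed by the reserved letters and the letters of $v$. After the operation with letter $z_1=a$ we have $X\subseteq\{a\}$. Hence, after the operation with letter $z_2=b$, every suffix of $v$ has value $0$ and record $b$. The values and records of the suffixes of $v$ determine their standard colours, and also their values and records after a standard step. So from then on they evolve as in the definition of the code.
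\end{proof}

\begin{proposition}\label{anchor}
Let $\alpha$ be an anchor with code $z$, let $q\in\Q$ and let $j=q(\alpha)$.
\begin{itemize}
\item[i)] Every sequence of operations that produces $q$ from $p^\circ$ ends with $z_1\cdots z_j$.
\item[ii)] If $j<h$, then $c_0(\alpha)=z_{j+1}$.
\item[iii)] If $1\leq e\leq j$, then $q_e(\alpha)=j-e$ and $c_e(\alpha)=*$. If $e>j$, then $q_e(\alpha)=0$ and $c_e(\alpha)=z_1$.
\end{itemize}
\end{proposition}

\begin{proof}
Write $\alpha=abv$. For $e\geq 1$, Lemma \ref{shortcut} gives $c_e(bv)\in\{*,b,0\}$. In particular $c_e(bv)\neq a$, and (iii) follows from the same lemma applied to $\alpha$.

Next we show that (ii) holds if some sequence producing $q$ ends with $z_1\cdots z_j$. Let $\Lambda$ and $X$ be as in the proof of Lemma \ref{code}. We distinguish three cases.
\begin{itemize}
\item $j=0$. By (S1) it is enough to see that $c_0(bv)\neq a$. If $q(bv)=0$, then $c_0(bv)\in\{b,0\}$. Otherwise $v$ has record $b$, so Lemma \ref{reset} gives $X(q)=\{b\}$ and $c_0(bv)=c_0(v)\in\Lambda\cup\{b\}$.
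\item $j=1$. Here $q(bv)=0$ and $c_0(\alpha)=c_0(bv)$. The last operation has letter $a$, so $X(q)\subseteq\{a\}$. By Lemma \ref{reset}(i) the exception in (S1) does not occur, and $c_0(bv)=b$.
\item $j\geq 2$. By (\ref{chain}) and Lemma \ref{code}, $c_0(\alpha)=c_0(\alpha^{(j+1)})=z_{j+1}$.
\end{itemize}

Finally we prove (i) by induction on the length of the sequence. For the empty sequence, $p^\circ(\alpha)=0$. Suppose that (i) holds for a sequence producing $q$, and append an operation $T_{e,x}$. If $\alpha$ restarts there is nothing to prove. If it advances, then by (ii) and (iii) either $e=0$, $x=z_{j+1}$ and the new value is $j+1$, or $e>j$, $x=z_1$ and the new value is $1$. In both cases (i) holds for the longer sequence.
\end{proof}

\begin{corollary}\label{local}
Let $\alpha$ be an anchor, let $u$ be a word and let $q\in\Q$.
\begin{itemize}
\item[i)] On the set $\{u'\alpha : u' \mbox{ is a suffix of } u\}$, the values and records in $q$ determine those in each $q_e$ and each $T_{e,a}q$.
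\item[ii)] If $\beta$ is an anchor whose code has the same first $h$ letters as the code of $\alpha$, then $q_e(u\alpha)=q_e(u\beta)$ for all $e$.
\end{itemize}
\end{corollary}

\begin{proof}
The rules that colour the children of a word $\xi$ in $c_e$, and that update its value and record, use only $e$, the letter of the step, the value and record of $\xi$ in $q$ and in $q_e$, and, if $q_e(\xi)<h$, the colour $c_e(\xi)$. For $\xi=\alpha$, Proposition \ref{anchor} expresses this colour in terms of $e$, $q(\alpha)$ and $z_1,\ldots,z_h$. Moreover $p^\circ(u'\alpha)=p^\circ(u')$ for every word $u'$. So the values and records in (i) are computed from those in $q$ by a recursion that depends on $\alpha$ only through $z_1,\ldots,z_h$. This proves (i), and (ii) follows by induction on the number of operations that produce $q$.
\end{proof}

\subsection{Good words and similar configurations}

From now on we put
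$$\ell=10h+1.$$
A position of a word is {\em stale} if its letter is reserved or occurs again further to the right. A word of length $\ell+1$ is {\em good} if it has at most $h$ stale positions, and {\em bad} otherwise. When a word is written from right to left, there are at most $\ell+h+6$ choices at each stale position. Hence
\begin{equation}\label{bad}
\mbox{the number of bad words is } O(d^{\ell-h}).
\end{equation}

We call $j$ an {\em anchor position} of a good word $\xi$ if $\xi^{(j)}$ is an anchor. This means that $j\leq 9h+2$ and that neither $j$ nor $j+1$ is stale. Thus
\begin{equation}\label{positions}
\mbox{all but at most $2h$ of the integers } 1,\ldots,9h+2 \mbox{ are anchor positions.}
\end{equation}
If $j$ is the first anchor position of $\xi$, so that $j\leq 2h+1$, we put $B(\xi)=\{\xi^{(1)},\ldots,\xi^{(j)}\}$. Two configurations are {\em similar} if they have the same values and records on $B(\xi)$ for every good word $\xi$.

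\begin{proposition}\label{similar}
Let $q,q'\in\Q$.
\begin{itemize}
\item[i)] If $q$ and $q'$ are similar, then so are $q_e$ and $q'_e$, and so are $T_{e,a}q$ and $T_{e,a}q'$.
\item[ii)] A sequence of operations with at least $3h+2$ distinct ordinary letters sends $q$ and $q'$ to similar configurations.
\item[iii)] The set $\Q$ has $O(d^{3h+2})$ similarity classes.
\end{itemize}
\end{proposition}

\begin{proof}
Part (i) follows from Corollary \ref{local}(i).

For (ii), let $\xi=u\alpha$ be a good word, where $\alpha$ starts at the first anchor position and has code $z$. By Proposition \ref{anchor} we can apply Lemma \ref{reset} with $\rho=\alpha$, and with $\Lambda$ formed by the reserved letters, the letters of $u$, and $z_1,\ldots,z_h$. This set contains at most $3h$ ordinary letters, so the sequence has two distinct letters outside it. Let $a$ be its first letter outside $\Lambda$, and $b$ its first letter outside $\Lambda\cup\{a\}$. Just before the first operation with letter $b$ we have $X\subseteq\{a\}$. Just after it, every word of $B(\xi)$ has value $0$ and record $b$, whether we started from $q$ or from $q'$. By Corollary \ref{local}(i) the agreement on $B(\xi)$ persists.

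For (iii), take a sequence of operations that produces $q$. If it has more than $3h+2$ distinct ordinary letters, replace it by its shortest final segment with $3h+2$ of them, applied to $p^\circ$. By (ii) the similarity class does not change. So we may assume that all ordinary letters of the sequence lie in a set $F$ of size $3h+2$. The definitions of $p^\circ$ and of the operations treat all ordinary letters alike. Therefore $q$ is invariant under the group of permutations of $\Sigma$ that fix every reserved letter and every letter of $F$. This group has $O(1)$ orbits on the words of length at most $\ell+2$, and the values of $q$ on these words determine its class. So each of the at most $d^{3h+2}$ sets $F$ accounts for $O(1)$ classes.
\end{proof}

\section{The digraph $G_h$}

We now attach a configuration to every sequence of arc labels, and obtain a digraph by identifying the sequences that behave alike.

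A {\em key} is a word of $3h+3$ ordinary letters. Since $d$ is large, Proposition \ref{similar}(iii) allows us to assign a configuration $q^K\in\Q$ to each key $K$ so that every similarity class of $\Q$ is represented. The words $K\tau$, of length $4h+4$, are called {\em signals}. A signal does not contain $*$, and it contains $\tau_h$ only as its last letter. In particular, two occurrences of signals never overlap.

We call a word $\omega$ a {\em history} when we think of it as read from left to right. Every history has a {\em state} $(q,e)$, where $q\in\Q$ and the {\em stage} $e$ satisfies $0\leq e\leq 2h$. The empty history has state $(p^\circ,0)$. If $\omega$ has state $(q,e)$, then the state of $\omega a$ is
\begin{itemize}
\item[(R1)] $(q^K,2h)$, if $\omega a$ ends with a signal $K\tau$;
\item[(R2)] $(q,e-1)$, if $e>0$ and $a=*$;
\item[(R3)] $(T_{e,a}q,0)$, in all other cases.
\end{itemize}
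Thus a signal opens a shortcut, which is followed for as long as the letter $*$ is read.

The configuration of a history with state $(q,e)$ is $q_e$, and its colouring is $c_e$. Reading a letter $a$ always changes the configuration by the step with this colouring and letter $a$. This is clear for (R2) and (R3). For (R1), note that the stage is $0$ after each letter of a signal other than the last. So by Lemma \ref{base} the step with the last letter leads to $p^\circ$, which is the configuration of the state $(q^K,2h)$.

Two states $(q,e)$ and $(q',e)$ with the same stage are {\em similar} if $q$ and $q'$ are. By Proposition \ref{similar}(i), their configurations are then similar. The states remain similar when the same letter is read, provided that it completes the same signal, or no signal, in both histories.

\subsection{Routes}

Let $\omega$ be a history of length at least $\ell$, and number its last $\ell$ letters $1,\ldots,\ell$. States, values and colours {\em at time $i$} are those of the prefix of $\omega$ that ends with letter number $i$.

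\begin{definition}
The history $\omega$ spells a word $\xi$ of length $\ell+1$ if, for all $i$ with $h\leq i\leq\ell$,
\begin{itemize}
\item[$(C_i)$] the word $\xi^{(i-h+1)}$ has value $h$ at time $i$.
\end{itemize}
\end{definition}

If $(C_i)$ holds and $i<\ell$, then $\xi^{(i-h+2)}$ has value $h-1$ at time $i$. By (\ref{chain}), $\xi^{(i+1)}$ then has value $0$, and
\begin{equation}\label{next}
(C_{i+1})\ \Longleftrightarrow\ \mbox{letter number $i+1$ is the colour of $\xi^{(i+1)}$ at time $i$.}
\end{equation}

\begin{lemma}\label{route}
Let $\omega$ be a history of length at least $\ell$.
\begin{itemize}
\item[i)] For each word $\xi$ of length $\ell+1$ there is exactly one word $w$ with $\ell-h\leq|w|\leq\ell$ such that $\omega w$ spells $\xi$.
\item[ii)] The history $\omega$ spells at least $d-1$ words.
\end{itemize}
\end{lemma}

\begin{proof}
Write $w=w'w''$ with $|w'|\leq h$ and $|w''|=\ell-h$. Condition $(C_h)$ says that $\xi$ has value $h$ after $\omega w'$. After a restart, $h$ further steps are needed to reach this value. So $\xi$ must advance on every letter of $w'$, and exactly one $w'$ is possible. Then (\ref{next}) determines $w''$. This proves (i).

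For (ii), at least $d-1$ words of length $1$ have value $0$ at time $\ell$. Each of them is the last letter of a word of length $h+1$ and value $h$, which we take as $\xi^{(\ell-h+1)}$. A word with value $h$ at time $i$ had value $h-1$ at time $i-1$, and so it had a child of value $h$ at that time. Thus we can choose the remaining letters of $\xi$ from right to left so that all conditions hold.
\end{proof}

For a good word, the last part of the route does not depend on the starting point.

\begin{lemma}\label{tail}
Let $j$ be an anchor position of a good word $\xi$, and let $z$ be the code of $\xi^{(j)}$. A history spells $\xi$ if and only if $(C_h),\ldots,(C_{j+h-1})$ hold and, for $j+h\leq i\leq\ell$, letter number $i$ is $z_{i-j+1}$. In this case the stage is $0$ at all times from $j+h-1$ to $\ell$.
\end{lemma}

\begin{proof}
Put $i_0=j+h-1$ and assume $(C_{i_0})$. The anchor $\xi^{(j)}$ has value $h$ at time $i_0$. By Proposition \ref{anchor}, the stage is then $0$ and every sequence of operations that produces the configuration at that time ends with $z_1\cdots z_h$.

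We proceed by induction on $i$, for $i_0\leq i<\ell$. Suppose that $(C_i)$ holds, that the letters numbered $i_0+1,\ldots,i$ are as stated, and that the stage is $0$ at all times from $i_0$ to $i$. Then the configuration at time $i$ is produced by a sequence that ends with $z_1\cdots z_{i-j+1}$. By (\ref{next}) and Lemma \ref{code}, condition $(C_{i+1})$ holds if and only if the next letter is $z_{i-j+2}$.

It remains to see that this letter does not complete a signal, so that the stage stays $0$. Suppose that it does, and consider the last $h+1$ letters, which form $\tau$. At most $h$ of them were read up to time $i_0$. These were read under (R3), so they are the last letters of a sequence of operations producing the configuration at time $i_0$, and hence they form a suffix of $z_1\cdots z_h$. The others are $z_{h+1},z_{h+2},\ldots$ Therefore $z$ contains $h+1$ nonzero reserved letters. By (\ref{codeletters}), $\xi$ has at least $h+1$ stale positions, a contradiction.
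\end{proof}

The next result is the key point of the construction.

\begin{proposition}\label{markov}
Let $\xi$ and $\eta$ be good words, let $\omega$ and $\omega'$ be histories that spell $\xi$, and let $w$ be any word. If $\omega w$ spells $\eta$, then so does $\omega' w$.
\end{proposition}

\begin{proof}
Put $t=|w|$. We keep the numbering of the letters of $\omega$ and $\omega'$, and continue it along $w$. The conditions for spelling $\eta$ then concern the times $t+h,\ldots,t+\ell$. We distinguish two cases.

\medskip
\noindent I) Case $t\leq 5h+1$. By (\ref{positions}) there is a $j$ with $t+1\leq j\leq t+4h+1\leq 9h+2$ such that both $\alpha=\xi^{(j)}$ and $\beta=\eta^{(j-t)}$ are anchors. In the history $\omega$, both have value $h$ at time $i_0=j+h-1\leq\ell$. By Proposition \ref{anchor} their codes have the same first $h$ letters. By Corollary \ref{local}(ii), for every word $u'$ the words $u'\alpha$ and $u'\beta$ have equal values after every history.

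Write $\eta=u\beta$. For each suffix $u'$ of $u$, the word $u'\beta$, and hence $u'\alpha$, has value $h$ in $\omega$ at time $i_0-|u'|$. So does $\xi^{(j-|u'|)}$. A word has at most one child of value $h$, so induction on $|u'|$ gives $u'\alpha=\xi^{(j-|u'|)}$. Since $\omega'$ also spells $\xi$, the word $u'\alpha$, and hence $u'\beta$, has value $h$ in $\omega'$ at time $i_0-|u'|$. Thus $\omega' w$ satisfies the conditions for $\eta$ up to time $i_0$.

By Lemma \ref{tail} applied to $\xi$, the histories $\omega w$ and $\omega' w$ have the same letters after time $i_0$. The same lemma applied to $\eta$ shows that $\omega' w$ spells $\eta$.

\medskip
\noindent II) Case $t\geq 5h+2$. Let $j$ be the first anchor position of $\xi$. By Lemma \ref{tail}, between time $j+h-1\leq 3h$ and time $\ell$ the two histories undergo the same standard operations. By (\ref{positions}) there are at least $(6h+2)-2h-h=3h+2$ anchor positions $i$ with $j+h\leq i\leq 6h+2$. For each of them, letter number $i$ is $\xi_i$, by (\ref{next}) and Proposition \ref{anchor}(ii). These letters are ordinary and distinct, because their positions are not stale. By Proposition \ref{similar}(ii), the two states at time $6h+2$ are similar.

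A signal that ends after time $\ell$ consists of letters with numbers at least $\ell+1-(4h+3)=6h-1>3h$, so it is common to $\omega w$ and $\omega' w$. Therefore the two states are similar at all times from $6h+2$ on. By Lemma \ref{tail}, whether $\eta$ is spelled depends only on the values on $B(\eta)$ at times from $t+h\geq 6h+2$ on, and on the letters read after time $t+h$. The claim follows.
\end{proof}

\subsection{Diameter and central vertices}

Two histories $\omega$ and $\omega'$ of length at least $\ell$ are {\em equivalent} if, for every word $w$, the histories $\omega w$ and $\omega' w$ spell the same good words. This is the usual Nerode equivalence of automata theory \cite{Nerode}. Let $G_h$ be the digraph whose vertices are the equivalence classes $[\omega]$, with an arc from $[\omega]$ to $[\omega a]$ for each $a\in\Sigma$. It is well defined and all its out-degrees equal $d$.

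\begin{proposition}\label{diam}
The digraph $G_h$ has diameter at most $19h+8$. In particular, it is finite.
\end{proposition}

\begin{proof}
Let $[\omega']$ and $[\omega]$ be two vertices. Write $\omega=\omega_0x$ with $|x|=\ell-h=9h+1$, unless this cut divides an occurrence of a signal. In that case move the cut back to the beginning of the signal. Then
$$9h+1\leq|x|\leq(9h+1)+(4h+3)=13h+4.$$
Signals do not overlap and are shorter than $x$, so the cut divides no signal of any history $\omega w$.

Let $(q,e)$ be the state of $\omega_0$. Choose a key $K$ with $q^K$ similar to $q$, and let $y$ be the signal $K\tau$ followed by $2h-e$ letters $*$. Then $|y|\leq 6h+4$, and $\omega' y$ has state $(q^K,e)$. Since $y$ ends with $\tau_h$ or $*$, the cut between $\omega' y$ and $xw$ divides no signal either. So the states of $\omega_0$ and $\omega' y$ are similar, and they remain similar while any word $xw$ is read.

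By Lemma \ref{tail}, the good words spelled by a history are determined by its last $\ell-h$ letters and the similarity classes of its last $\ell-h+1$ configurations. Hence $\omega' yx$ is equivalent to $\omega$. This gives a walk from $[\omega']$ to $[\omega]$ of length $|yx|\leq 19h+8$.
\end{proof}

\begin{proposition}\label{count}
The number of $\ell$-central vertices of $G_h$ is at least
$$d^{\ell}+d^{\ell-1}+\cdots+d^{\ell-h}-O(d^{\ell-h-1}).$$
\end{proposition}

\begin{proof}
Let $\xi$ be a good word. The histories that spell $\xi$ are equivalent by Proposition \ref{markov}, and a history equivalent to one of them spells $\xi$ too. So they form exactly one vertex $v_\xi$. By Lemma \ref{route}(i), from every vertex there is exactly one walk to $v_\xi$ with length between $\ell-h$ and $\ell$. In other words, equation (\ref{bosak}) holds in the column of $v_\xi$, and this vertex is $\ell$-central.

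Fix a history $\omega$ of length $\ell$ and consider the $d^{\ell-h}+\cdots+d^{\ell}$ words $w$ with $\ell-h\leq|w|\leq\ell$. If $\omega w$ spells no good word, then it spells at least $d-1$ bad words, by Lemma \ref{route}(ii). Each bad word is spelled for only one $w$. By (\ref{bad}), there are $O(d^{\ell-h-1})$ words $w$ of this kind. Every other $w$ leads from $[\omega]$ to some vertex $v_\xi$, and these vertices are distinct by the uniqueness of the walks.
\end{proof}

\section{Existence of digraphs close to the Moore bound for fixed diameter $k$ and large degree $d$}

We can now combine the digraph $G_h$ with the reduction of Section 2.

\begin{theorem}\label{main}
For every integer $h\geq 2$ there is a constant $C_h$ such that, for all $d\geq 2$ and all $k\geq 19h+8$,
$$n_{d,k}\geq d^k+d^{k-1}+\cdots+d^{k-h}-C_h\,d^{k-h-1}.$$
Consequently $M_{d,k}-n_{d,k}\leq (C_h+2)\,d^{k-h-1}$.
\end{theorem}

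\begin{proof}
The digraph $G_h$ is defined for all $d\geq d_h$, where $d_h$ depends only on $h$. By Proposition \ref{diam} its diameter is at most $k$. Lemma \ref{central} and Proposition \ref{count} give
$$n_{d,k}\geq d^{k-\ell}\big(d^{\ell}+\cdots+d^{\ell-h}-O(d^{\ell-h-1})\big),$$
which is the required bound. For $d<d_h$ the bound is trivial if we take $C_h\geq 2d_h^{h+1}$. The last assertion holds because $1+d+\cdots+d^{k-h-1}\leq 2d^{k-h-1}$.
\end{proof}

Taking $h=2$ we obtain the third term of $n_{d,k}$, which the Kautz digraphs miss.

\begin{corollary}
Uniformly for $k\geq 46$,
$$n_{d,k}=d^k+d^{k-1}+d^{k-2}+O(d^{k-3}).$$
In particular, there is an absolute constant $d_0$ such that $n_{d,k}>d^k+d^{k-1}$ for all $d\geq d_0$ and $k\geq 46$.
\end{corollary}

Since $h$ may grow linearly with $k$, the error term saves a power of the Moore bound that does not depend on the diameter.

\begin{corollary}
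For every fixed $k$, as $d\to\infty$,
$$n_{d,k}=M_{d,k}-O_k\big(M_{d,k}^{22/23}\big).$$
\end{corollary}

\begin{proof}
For $k\leq 45$ the Kautz digraphs have defect $O(d^{k-2})$, and $2\geq k/23$. For $k\geq 46$ apply Theorem \ref{main} with $h=\lfloor(k-8)/19\rfloor$, and note that $k\leq 19h+26\leq 23(h+1)$.
\end{proof}

Table \ref{summary} collects the bounds on the defect for fixed diameter and growing degree. Its last three rows are the new ones.

\begin{table}[htb]
\begin{center}
\begin{tabular}{c|c|l}
Diameter & $M_{d,k}-n_{d,k}$ & Construction\\ \hline
$k=1$ & $0$ & complete digraphs\\
$k=2$ & $1$ & Kautz digraphs\\
$3\leq k\leq 45$ & $O(d^{k-2})$ & Kautz digraphs\\
$46\leq k\leq 64$ & $O(d^{k-3})$ & Theorem \ref{main} with $h=2$\\
$65\leq k\leq 83$ & $O(d^{k-4})$ & Theorem \ref{main} with $h=3$\\
$k\geq 19h+8$ & $O(d^{k-h-1})$ & Theorem \ref{main}
\end{tabular}
\caption{The defect for fixed $k$ and $d\to\infty$.}
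\label{summary}
\end{center}
\end{table}

We have not tried to optimise the threshold $19h+8$. The constants $C_h$ and $d_0$ are effective but very large, because of the count in Proposition \ref{similar}(iii), so the theorem gives no new records for small degrees. It also leaves open whether the Kautz digraphs of large degree are optimal for some $k$ with $3\leq k\leq 45$, and whether the defect tends to infinity with $d$ for fixed $k\geq 3$.

\end{document}
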